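# Accelerated stochastic gradient descent is optimal among algorithms with subquadratic memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Accelerated stochastic gradient descent solves noiseless least squares with Gaussian covariates of condition number $\kappa$ from $O(d\sqrt\kappa\log(1/\varepsilon))$ samples, storing two vectors. With unlimited memory, $d$ samples suffice. We prove that every streaming algorithm with $d^{2-\alpha}$ bits of memory needs $\Omega(d\sqrt\kappa\log(1/\varepsilon))$ samples, provided $\kappa$ exceeds an absolute constant and $\sqrt\kappa\log(1/\varepsilon)\le d^{\alpha/31}$. No assumption is made on the form of the algorithm. This proves the condition-number conjecture of Sharan, Sidford and Valiant for memory $d^{2-\alpha}$ and signals in the unit ball, with the sharp rate in this range.

## 1. Problem and results

An *instance* is a pair $(H,x_*)$ with $\kappa^{-1}I\preceq H\preceq I$, $x_*\in\mathbb R^d$ and $|x_*|\le1$. Both are unknown. The learner reads independent samples
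$$a_i\sim N(0,H),\qquad b_i=\langle a_i,x_*\rangle .$$
An *$S$-bit learner* keeps one of $2^S$ states between samples. Its transitions are arbitrary Borel functions of the state, the exact current sample, the time and a random seed. Its output $\hat x$ is a function of the final state and the seed. It *succeeds* if $|\hat x-x_*|\le\varepsilon$.

### Previous results

**Upper bound.** Jain, Kakade, Kidambi, Netrapalli and Sidford [2] showed that stochastic gradient descent can be accelerated for least squares. Even et al. [1, Theorem 4] gave a short proof for noiseless labels, using their continuized Nesterov method. For Gaussian covariates their moment conditions hold with $R^2=\tilde\kappa=d+2$, and their theorem gives
$$\mathbb E|x_t-x_*|^2\le 2\exp\Big(-\frac{t}{(d+2)\sqrt\kappa}\Big) \tag{1}$$
after a Poisson$(t)$ number of samples.

**Lower bounds.** The factor $\sqrt\kappa\log(1/\varepsilon)$ is optimal for algorithms that see only gradients or matrix-vector products [3, 4, 5]. Those bounds do not apply to a learner that sees the samples, since it can store $d$ of them and solve the system. A lower bound against all learners must therefore use memory.

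Sharan, Sidford and Valiant [6] proved the first such bound. For $H=I$, exponentially small label noise and $d^2/4$ bits, accuracy $d^{-r}$ requires $\Omega(d\log r)$ samples. They conjectured that, for Gaussian covariates with polynomially bounded $\kappa$, recovering a unit vector to constant error requires either $\Omega(d^2)$ bits or $d\cdot\mathrm{poly}(\kappa)$ samples.

The best lower bound I know is due to OpenAI [7]: $\Omega(d\log(1/\varepsilon))$ samples for $H=I$, exact labels and $O(d^2)$ bits. It does not grow with $\kappa$. Other lower bounds treat one pass over a finite system [8], restricted classes of gradient methods [9, 10], or nonsmooth optimization with an oracle [11].

### New results

**Theorem 1.** There are absolute constants $c,\kappa_0,d_0>0$ with the following property. Let $d\ge d_0$, $\kappa\ge\kappa_0$, $0<\varepsilon\le1/2$ and
$$d\le S\le \frac{d^2}{\big(\sqrt\kappa\,\log(1/\varepsilon)\,\log d\big)^{30}} .$$
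There is a distribution on instances for which every $S$-bit learner using at most $c\,d\sqrt\kappa\log(1/\varepsilon)$ samples succeeds with probability at most $e^{-d/\sqrt\kappa}$.

**Corollary 2.** Fix $\alpha\in(0,1/2]$. Let $d$ be large and $S=\lfloor d^{2-\alpha}\rfloor$.

1. If $\kappa\ge\kappa_0$, $\varepsilon\le1/2$ and $\sqrt\kappa\log(1/\varepsilon)\le d^{\alpha/31}$, then $\Theta(d\sqrt\kappa\log(1/\varepsilon))$ samples are necessary and sufficient to succeed with probability $2/3$ on every instance. The continuized method attains this bound.
2. If $\kappa_0\le\kappa\le d^p$ with $p\ge1$, then error $1/2$ requires $\Omega(d\,\kappa^{\alpha/(31p)})$ samples.
3. If $Cd\le t\le d^{1+\alpha/32}$, with $C$ an absolute constant, then every $S$-bit learner using $t$ samples has expected excess risk $\Omega(d^2/t^2)$ on some instance with $H\preceq I$.

Theorem 1 differs from the literal conjecture of [6] in two ways. It does not reach memory $cd^2$. Also, its hard signals have norm in $[1-1/d,1]$ rather than exactly $1$. The exponent 30 is not optimized.

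### Outline

The hard problem is to find the kernel vector $v$ of a nearly square Gaussian matrix $G$ from random combinations of its rows. Wishart instances were used for query lower bounds in [4].

Section 3 treats slightly noisy samples. We reveal some combinations of the rows of $G$ and a small subspace $X$. The likelihood of the learner's states then hardly changes under rank-one perturbations of $G$ that avoid both. Two integrations by parts show that $d/8$ further samples can improve on $\operatorname{dist}(v,X)$ only by a factor $1+O(\kappa^{-1/2})$. Revealing a small structured part to make the rest look random is an idea from lifting theorems [12]; compare also the marked subspaces of [11].

Section 4 shows that a learner with limited memory cannot exploit the absence of noise. Section 5 converts kernel finding into regression.

## 2. Setup

We write $P_V$ and $P_V^\perp$ for the projections onto $V$ and $V^\perp$, $\|\cdot\|$ for the operator norm, $\operatorname{row}(A)$ for the row space, and $\partial g[\Delta]$ for a directional derivative. Constants $C,c$ are absolute, and $o(\cdot)$ is uniform as $d\to\infty$.

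We use four standard facts.

* The unit sphere of $\mathbb R^k$ has a $\frac12$-net of size at most $5^k$.
* Let $Z$ be an $N\times k$ standard Gaussian matrix, $k\le N$. Its singular values lie within $\sqrt k+t$ of $\sqrt N$ with probability at least $1-2e^{-t^2/2}$. Also $\mathbb Ee^{t\|Z\|}\le e^{2t\sqrt N+t^2/2}$ for $t\ge0$ [13].
* (Matrix Chernoff [14].) If $Y_i\succeq0$ are independent $d\times d$ matrices with $\|Y_i\|\le\tau$ and $\sum\mathbb EY_i=I$, then $\sum Y_i\succeq I/2$ with probability at least $1-de^{-1/(8\tau)}$.
* If $Z\sim N(0,\tau^2I)$ and $\mathcal E$ is an event, then
$$|\mathbb E[Z\mid\mathcal E]|^2\le2\tau^2\log(1/\Pr(\mathcal E)). \tag{2}$$
This follows from Jensen's inequality applied to $e^{\langle\theta,Z\rangle}$.

**Parameters.** Let $\delta$ be below a small absolute constant. Put $\ell=\log(1/\varepsilon)$ and $R=\ell\log d/\delta$, and assume
$$d\le S\le d^2/R^{30}. \tag{3}$$
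Set
$$N=d+\lceil\delta d\rceil,\quad n=\lfloor d/R^{13}\rfloor,\quad B_0=\lfloor d/(8n)\rfloor,\quad T=\lfloor c_0\ell/\delta\rfloor,$$
$$B=TB_0,\qquad \sigma=R^{-3},\qquad \Lambda=100T .$$
A *step* will consist of $n$ samples, and a *round* of $B_0$ steps. The constant $c_0\le1$ is fixed in Section 3.4, and $\delta$ is small enough that $T\ge1$. We have
$$\max(\log d,1/\delta)\le R\le d^{1/30},\quad T\le \frac R{\log d},\quad B\le R^{14}\le n,\quad \frac{BS}n\le\frac{2d}{R^3},\quad \frac dR=o(\delta d).$$

**The hidden pair.** Let $v$ be uniform on the unit sphere of $\mathbb R^d$. Given $v$, let $G\in\mathbb R^{N\times d}$ have independent $N(0,P_v^\perp)$ rows. Rotation invariance gives the following.

**Fact A.** Fix a subspace $\mathcal Y\subset\mathbb R^N$ of dimension $j\le d/2$, and condition on $P_{\mathcal Y}G$. Then $K=\ker(P_{\mathcal Y}G)$ has dimension $d-j$, and $v$ is uniform on its unit sphere. Given $v$ as well, the other $N-j$ rows of $G$, taken in an orthonormal basis of $\mathcal Y^\perp$, are independent $N(0,P_v^\perp)$.

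## 3. A lower bound for noisy protocols

Fix matrices $\Gamma_1,\dots,\Gamma_B\in\mathbb R^{n\times N}$ such that
$$\sum_s|\Gamma_sy|^2\le\Lambda|y|^2\quad\text{for all }y. \tag{4}$$

A *noisy protocol* with $q\le B$ steps has a fixed *open space* $\mathcal O\subset\mathbb R^N$, a seed $\omega$ independent of $(v,G)$, and $S$-bit messages $M_1,\dots,M_q$. Its history after step $s$ is
$$\mathcal H_s=(\omega,P_{\mathcal O}G,M_1,\dots,M_s).$$
The history $\mathcal H_{s-1}$ determines a subspace $W_s\subset\mathbb R^d$. These subspaces increase with $s$ and have dimension at most $\delta d/2$. The message $M_s$ is a randomized function of $\mathcal H_{s-1}$ and
$$\Gamma_sG+\sigma Z_sP_{W_s}^\perp ,$$
where $Z_s$ is a fresh $n\times d$ standard Gaussian matrix. An *estimate* is a subspace $X\subset\mathbb R^d$ of dimension at most $\delta d$ determined by $\mathcal H_q$.

To *open* step $s$ is to add $\operatorname{row}(\Gamma_s)$ to $\mathcal O$ and to move the noise and coins of that step into the seed. This gives another noisy protocol, with the same law of $(v,G,M_1,\dots,M_q)$.

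**Theorem 3.** If $\dim\mathcal O\le d/16$, every estimate $X$ satisfies $\Pr(\operatorname{dist}(v,X)\le\varepsilon)\le e^{-16\delta d}$.

Choose an even integer $m$ with $32\delta d\le m\ell\le33\delta d$, so that $m\le48\delta d$. Our potential is
$$F(X)=\max(\operatorname{dist}(v,X),\varepsilon)^{-m}\in[1,e^d].$$

### 3.1 Making each message insensitive

Call a probability measure $\widetilde\Pr$ a *tilt* if its density with respect to the law of the protocol is at most $e^d$ and depends only on $(v,G,\mathcal H_q)$ and on independent auxiliary randomness.

**Lemma 4.** For each step $s$ one can define a list $\Phi_s$ of vectors in $\mathbb R^n$, taking finitely many values, and a matrix $D_s\in\mathbb R^{n\times d}$. Both are functions of $\mathcal H_{s-1}$, $\Gamma_sG$ and the suitably enlarged randomness of step $s$. They have the following properties.

(a) Fix $\mathcal H_{s-1}$ and a value $o$ of $(M_s,\Phi_s)$. Let $g(Y)$ be the probability of $o$ when $\Gamma_sG=Y$. Then $g$ is smooth, with bounded derivatives, along matrices whose rows lie in $W_s^\perp$. If $u$ is orthogonal to the vectors listed in $o$, and $w\perp W_s$, then
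$$\partial g(Y)[uw^\top]=g(Y)\,u^\top\mathbb E[D_s\mid Y,o]\,w .$$

(b) Under every tilt, the lists have expected total length at most $BS/n$, and
$$\widetilde{\mathbb E}\max_s\|D_s\|^2\le C\sigma^{-2}n\log^3d .$$

*Proof.* Fix the step and its history, and drop the index $s$.

*Construction.* Let $L=\lceil2\log_2d\rceil+1$ and $\sigma'=\sigma/\sqrt L$. Generate the noise in $L$ stages:
$$Y^L=Y,\qquad Y^{i-1}=Y^i+\sigma'Z^i\quad(i=L,\dots,1).$$
The $Z^i$ are independent, with independent $N(0,P_W^\perp)$ rows. The message $M$ is computed from $Y^0$. Put $Z^0=0$. For $i=1,\dots,L$ in turn, define
$$D^i=\mathbb E\big[Z^i-Z^{i-1}\mid Y^i,M,\Phi^1,\dots,\Phi^{i-1}\big].$$

For $i<L$, obtain the list $\Phi^i$ greedily from $D^i$. Fix an ordered $\frac12$-net of the sphere of $\mathbb R^n$, and start with the empty list. While $\|P_{\Phi^i}^\perp D^i\|>10\sqrt n$, append the first net vector $\phi$ with $|\phi^\top P^\perp_{\Phi^i}D^i|\ge5\sqrt n$. Each addition enlarges the span of the list and lowers $\|P^\perp_{\Phi^i}D^i\|_F^2$ by at least $25n$. The length of the list therefore satisfies
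$$|\Phi^i|\le\min\big(n,\ \|D^i\|_F^2/(25n)\big). \tag{5}$$
Set
$$\Phi=(\Phi^1,\dots,\Phi^{L-1}),\qquad D=\frac1{\sigma'}\Big(\sum_{i<L}P^\perp_{\Phi^i}D^i+D^L\Big).$$

*Proof of (a).* The pair $(M,\Phi)$ depends on $Y$ only through $Y+\sigma'Z^L$. So $g$ is a Gaussian convolution of a bounded function, and
$$\partial g(Y)[uw^\top]=\frac1{\sigma'}\,\mathbb E\big[u^\top Z^Lw\ \mathbf 1_{(M,\Phi)=o}\big].$$
Write $Z^L=\sum_{i\le L}(Z^i-Z^{i-1})$. For each $i$, the indicator is a function of $(Y^i,\dots,Y^L,M,\Phi^{<i})$. The conditional mean of $Z^i-Z^{i-1}$ given these variables is $D^i$, because $Z^1,\dots,Z^i$ and the coins are independent of $Y^i,\dots,Y^L$. We may thus replace $Z^L$ by $\sum_iD^i$. Finally, $u^\top D^i=u^\top P^\perp_{\Phi^i}D^i$ for $i<L$.

*Proof of (b).* Let $\mu_i=\widetilde{\mathbb E}\|D^i\|_F^2$. Let $\pi_0$ be the conditional probability of the realized $M$ given the history and $Y^1$. By (2), $\|D^1\|_F^2\le2\log(1/\pi_0)$. Since $\mathbb E[1/\pi_0]\le2^S$, Jensen's inequality gives
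$$\mu_1\le2\log(e^d2^S)\le4S .$$

Now let $1\le i<L$. The difference $Z^{i+1}-Z^i$ is independent of the sum $Z^{i+1}+Z^i$. It is therefore independent of $(Y^{i+1},Y^{i-1},\dots,Y^0)$, and hence of $(Y^{i+1},M,\Phi^{<i})$. Applying (2) conditionally on the latter variables gives
$$\|D^{i+1}\|_F^2\le4\log(1/\pi_i),$$
where $\pi_i$ is the conditional probability of the realized $\Phi^i$.

This conditional law of $\Phi^i$ is unchanged by the tilt. Indeed, given the past history, $Y^{i+1}$ and $M$, the variables $Y^0,\dots,Y^i$ are independent of everything on which the tilt depends.

Give each possible list of length $k$ the weight $2^{-k-1}5^{-nk}$. These weights sum to at most one. Nonnegativity of relative entropy then gives $\widetilde{\mathbb E}\log(1/\pi_i)\le1+3n\widetilde{\mathbb E}|\Phi^i|$. With (5),
$$\mu_{i+1}\le4+\tfrac12\mu_i,\qquad\text{so}\qquad\mu_i\le8+2^{1-i}\cdot4S .$$
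Hence $\widetilde{\mathbb E}|\Phi|\le(8L+8S)/(25n)\le S/n$, and $\mu_L\le9$.

Lastly, $\|D\|\le(10L\sqrt n+\|D^L\|_F)/\sigma'$. Bound the maximum of $\|D^L\|_F^2$ over the steps by the sum, whose mean is at most $9B\le9n$. ∎

### 3.2 A few random steps contain the common directions

**Lemma 5.** Let $D_1,\dots,D_q$ be matrices with $d$ columns and $\|D_s\|\le\theta$. Let $A$ consist of $a$ independent uniform indices, where $32\log d\le a\le d$. Put $X_A=\sum_{s\in A}\operatorname{row}(D_s)$. Then
$$\mathbb E\sup_{w\perp X_A,\,|w|\le1}\ \sum_s|D_sw|^2\le C\theta^2\,\frac qa\,\log d .$$

*Proof.* Let $\mathcal J=\sum_sD_s^\top D_s$ and $\gamma=32\theta^2(q/a)\log d$. For each sampled index $s$, form
$$\frac1a(\mathcal J+\gamma I)^{-1/2}(qD_s^\top D_s+\gamma I)(\mathcal J+\gamma I)^{-1/2}.$$
These matrices have norm at most $1/(16\log d)$, and their means sum to $I$. With probability at least $1-1/d$, their sum is at least $I/2$. For $w\perp X_A$ this gives $\gamma|w|^2\ge\frac12w^\top(\mathcal J+\gamma I)w$, that is, $w^\top\mathcal Jw\le\gamma|w|^2$. On the remaining event use $\|\mathcal J\|\le q\theta^2$. ∎

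### 3.3 Two integrations by parts

Fix $\mathcal Y$ as in Fact A and condition on $P_{\mathcal Y}G$. Fix subspaces $X,X'\subset\mathbb R^d$ of dimension at most $\delta d$. Let $E=P_K(X+X')$, and write
$$v=p+\rho f,\qquad p=P_Ev,\quad|f|=1,\quad\rho>0 .$$
Since $f\in K$ and $f\perp E$, we have $f\perp X+X'$. Define
$$r=Gp/\rho=-Gf\in\mathcal Y^\perp,\qquad\Delta=P_X^\perp p,\qquad\beta=\frac{|\Delta|}{\sqrt{\rho^2+|\Delta|^2}} .$$
The decomposition $v=P_Xv+\Delta+\rho f$ is orthogonal, and $\operatorname{dist}(v,X')\ge\rho$. Therefore
$$\operatorname{dist}(v,X)=\frac{\rho}{\sqrt{1-\beta^2}}\le\frac{\operatorname{dist}(v,X')}{\sqrt{1-\beta^2}} . \tag{6}$$
Let $z=\sqrt{1-\beta^2}\,\Delta/|\Delta|-\beta f$, with $z=0$ if $\Delta=0$. Then $|z|\le1$, $z\perp X$, $z\perp v$ and $\langle p,z\rangle=\rho\beta$.

**Lemma 6.** Let $\mathcal L(G)\in[0,1]$ be smooth, with bounded derivatives, along the span of the matrices $uw^\top$ with $u\perp\mathcal Y$ and $w\perp X$. Put $F'=F(X')$. Then
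$$\mathbb E\big[F'\mathcal L\,|r|^2\big]\le52\,\delta d\ \mathbb E[F'\mathcal L]-\mathbb E\big[F'\,\partial\mathcal L[rf^\top]\big], \tag{7}$$
$$(N-j)\,\mathbb E[F'\mathcal L\,\beta]=\mathbb E\big[F'\mathcal L\,\langle r,Gz\rangle\big]-\mathbb E\big[F'\,\partial\mathcal L[rz^\top]\big]. \tag{8}$$

*Proof.* Let $G'$ consist of the $N-j$ unrevealed rows.

For (7), condition on $f$ and use the coordinates $x=p/\rho\in E$ and $G_0=G'P_f^\perp$. Then
$$v=\frac{x+f}{\sqrt{1+|x|^2}},\qquad r=G_0x,\qquad G'=G_0-(G_0x)f^\top .$$
Since $v$ is uniform on the sphere of $K$, the density of $x$ is proportional to $(1+|x|^2)^{-(d-j)/2}$. Given $x$, each row of $G_0$ is a centered Gaussian on $f^\perp$ with inverse covariance $I+xx^\top$. The joint density of $(x,G_0)$ is therefore proportional to
$$\psi=(1+|x|^2)^{(N-d)/2}\exp\big(-\tfrac12\|G_0\|_F^2-\tfrac12|G_0x|^2\big).$$
Note that $j$ has cancelled.

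Integrate $\operatorname{div}_x(x\,\psi F'\mathcal L)$ over $x$ and then over $G_0$. There is no boundary term, because $G_0$ is almost surely injective on $E$. All terms are integrable, because $|r|\le\|G\|$. We obtain
$$\mathbb E\Big[F'\mathcal L\Big(\dim E+\frac{(N-d)|x|^2}{1+|x|^2}-|r|^2+x\cdot\nabla_x\log F'\Big)\Big]=\mathbb E\big[F'\,\partial\mathcal L[rf^\top]\big].$$
We have $\operatorname{dist}(v,X')^2=(1+|P_{X'}^\perp x|^2)/(1+|x|^2)$. So $F'$ is locally Lipschitz in $x$, and $|x\cdot\nabla_x\log F'|\le m$. Now (7) follows from $\dim E+(N-d)+m\le52\delta d$.

For (8), condition on $v$. This fixes $p,\rho,z$ and $F'$. The matrix $G'$ is standard Gaussian on the space of matrices with rows in $v^\perp$. On that space, the linear vector field $G'\mapsto G'pz^\top/\rho=rz^\top$ has divergence $(N-j)\beta$. Its inner product with $G'$ is $\langle r,Gz\rangle$. Gaussian integration by parts gives (8). ∎

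### 3.4 Proof of Theorem 3

For $0\le t\le T$, let $\Psi_t$ be the supremum of $\mathbb EF(X)$ over estimates of protocols with $tB_0$ steps and
$$\dim\mathcal O\le d/16+(T-t)d/R .$$
The right side is at most $d/8$.

**No steps.** Apply Fact A with $\mathcal Y=\mathcal O$, and put $k=\dim P_KX\le\delta d$. We have $\operatorname{dist}(v,X)\ge\operatorname{dist}(v,P_KX)$. The square of the latter has law $\mathrm{Beta}(\frac{d-j-k}2,\frac k2)$. Its moment of order $-m/2$ is
$$\prod_{i=1}^{m/2}\Big(1+\frac k{d-j-k-2i}\Big)\le e^{C\delta m}.$$
Thus $\Psi_0\le e^{C\delta m}$.

**One more round.** We show that
$$\Psi_{t+1}\le2e^{C\delta m}\,\Psi_t . \tag{9}$$
Take a protocol admissible for $\Psi_{t+1}$, with estimate $X'$, and let $q=tB_0$. Let $\mathcal O'$ be the sum of $\mathcal O$ and the row spaces of the $\Gamma_s$ in the last round. Let $\omega'$ be the randomness of that round. Then $\dim\mathcal O'\le d/4$, and $X'$ is a function of $(\mathcal H_q,P_{\mathcal O'}G,\omega')$.

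Let $\widetilde\Pr$ have density $F(X')/\mathbb EF(X')$. It is a tilt of the first $q$ steps.

*An earlier estimate.* Apply Lemma 4 to the first $q$ steps. Independently sample $A$ as in Lemma 5, with $a=\lfloor d/(Rn)\rfloor$. Put
$$X=W_q+X_A,\qquad\zeta^2=\Lambda\sup_{w\perp X,\,|w|\le1}\sum_{s\le q}|D_sw|^2 .$$
If $q=0$, take $A$ empty, $X=\{0\}$ and $\zeta=0$.

We have $\dim X\le\delta d/2+an\le\delta d$. For fixed $A$, the subspace $X$ is an estimate for the $q$-step protocol with the steps in $A$ opened. Opening them adds at most $d/R$ to $\dim\mathcal O$. Hence
$$\mathbb EF(X)\le\Psi_t . \tag{10}$$
Since $B/a\le TR$, Lemmas 4 and 5 give
$$\widetilde{\mathbb E}\zeta^2\le CT^2R\,\sigma^{-2}n\log^4d\le CR^{11}n\le\delta d. \tag{11}$$

*The revealed rows.* Define
$$\mathcal Y=\mathcal O'+\sum_{s\in A}\operatorname{row}(\Gamma_s)+\operatorname{span}\{\Gamma_s^\top\phi:\ s\le q,\ s\notin A,\ \phi\in\Phi_s\}.$$
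Let $\mathcal E$ be the event $\dim\mathcal Y\le d/2$. Since $BS/n=o(d)$, Lemma 4(b) gives $\widetilde\Pr(\mathcal E)=1-o(1)$.

*Applying Lemma 6.* Fix $A$, $\omega$, $\omega'$ and the randomness of the steps in $A$. Fix also one of the finitely many values $o$ of
$$\big((M_s)_{s\le q},\ (\Phi_s)_{s\le q,\,s\notin A}\big)$$
for which $\mathcal E$ holds. This determines $\mathcal Y$. We keep $(v,G)$ distributed according to its prior, and let $\mathcal L(G)$ be the probability of the outcome $o$ given $G$.

The function $\mathcal L$ is a product of one factor for each step. Once $P_{\mathcal Y}G$ is also fixed, the histories, the subspaces $W_s,X,X'$ and the factors with $s\in A$ are constant. Each other factor has the form $g(\Gamma_sG)$ of Lemma 4(a). Since $W_s\subset X$, Lemma 6 applies.

Because $r\perp\mathcal Y$, the vector $\Gamma_sr$ is orthogonal to $\Phi_s$. So for $w\in\{f,z\}$, Lemma 4(a), Cauchy–Schwarz and (4) give
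$$\big|\partial\mathcal L[rw^\top]\big|=\mathcal L\,\Big|\mathbb E\Big[\sum_{s\notin A}(\Gamma_sr)^\top D_sw\ \Big|\ v,G,o\Big]\Big|\le\mathcal L\,|r|\ \mathbb E[\zeta\mid v,G,o].$$
Insert this in (7) and (8). Average over $P_{\mathcal Y}G$, sum over $o$, average over the other fixed variables, and divide by $\mathbb EF(X')$. The result is
$$\widetilde{\mathbb E}[\mathbf 1_{\mathcal E}|r|^2]\le52\,\delta d+\widetilde{\mathbb E}[\mathbf 1_{\mathcal E}|r|\zeta],\qquad
\frac d2\,\widetilde{\mathbb E}[\mathbf 1_{\mathcal E}\beta]\le\widetilde{\mathbb E}\big[\mathbf 1_{\mathcal E}|r|(\|G\|+\zeta)\big].$$

The first inequality and (11) give $\widetilde{\mathbb E}[\mathbf 1_{\mathcal E}|r|^2]\le C\delta d$. The tail bound for $\|G\|$ and the bound $e^d$ on the tilt give $\widetilde{\mathbb E}\|G\|^2\le Cd$. The second inequality then gives
$$\widetilde{\mathbb E}[\mathbf 1_{\mathcal E}\beta]\le C\sqrt\delta .$$
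By Markov's inequality, with tilted probability at least $1/2$, both $\mathcal E$ and $\beta^2\le C\delta$ hold. On that event, (6) gives $F(X')\le e^{C\delta m}F(X)$. By the definition of the tilt,
$$\tfrac12\,\mathbb EF(X')\le e^{C\delta m}\,\mathbb EF(X).$$
With (10), this proves (9).

**Conclusion.** Since $\delta m\ge1$, we have $\Psi_T\le e^{C\delta mT}$, where $C$ does not depend on $c_0$. Choose $c_0$ so that this is at most $e^{m\ell/2}$. A shorter protocol can be padded with constant messages. Markov's inequality now gives
$$\Pr(\operatorname{dist}(v,X)\le\varepsilon)\le e^{-m\ell}\,\Psi_T\le e^{-16\delta d}.\qquad∎$$

### 3.5 A crude bound at very small scales

**Lemma 7.** In a noisy protocol with $\dim\mathcal O\le d/16$, let $U=W_q+\operatorname{row}(P_{\mathcal O}G)$, and let $V$ be an estimate. For $0<t\le e^{-R^8}$,
$$\Pr\big(\|G\|\le3\sqrt N,\ \operatorname{dist}(v,U)\ge\varepsilon,\ \operatorname{dist}(v,U+V)\le t\big)\le t^{d/8}.$$

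*Proof.* Let $f$ be the unit vector along $P_U^\perp v$. Let $\mathcal A$ be the set of unit vectors of $U^\perp$ within distance $t/\varepsilon$ of $P_U^\perp V$. The event implies $f\in\mathcal A$. We have $\dim U^\perp\ge0.9d$ and $\dim V\le\delta d$. Covering the sphere of $P_U^\perp V$ by balls of radius $t/\varepsilon$ shows that $\mathcal A$ has uniform measure at most $C^d(t/\varepsilon)^{d/2}$.

Let $\Xi_s=\Gamma_sGP^\perp_{W_s}+\sigma Z_s$. Step $s$ sees $\Gamma_sGP_{W_s}+\Xi_sP_{W_s}^\perp$. Given $(\omega,v,G)$, the joint density of the $\Xi_s$ and the messages is a product of Gaussian densities and message probabilities.

Fix $\omega$, $P_{\mathcal O}G$, and values of the messages and of the $\Xi_s$. This fixes $U$ and $\mathcal A$. Draw $f'$ uniformly from the sphere of $U^\perp$, and let $O=I-2yy^\top$ be the reflection that exchanges $f$ and $f'$. The involution
$$(v,G,f')\mapsto(Ov,GO,f)$$
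preserves the prior law of the triple, given $P_{\mathcal O}G$. It also preserves $\|G\|$, $P_{\mathcal O}G$ and each $GP_{W_s}$. So it changes only the Gaussian densities. The ratio of the new product to the old one is at most
$$\exp\Big(\sigma^{-1}\sum_s\langle Z_s,\Gamma_s(GO-G)\rangle\Big)\le\exp\Big(2\sigma^{-1}\|G\|\,\Big\|\sum_s\Gamma_s^\top Z_s\Big\|\Big).$$
Changing variables, we get
$$\Pr(f\in\mathcal A,\ \|G\|\le3\sqrt N)\le\mathbb E\Big[\mathbf 1_{f'\in\mathcal A}\exp\Big(6\sigma^{-1}\sqrt N\,\Big\|\sum_s\Gamma_s^\top Z_s\Big\|\Big)\Big].$$

By (4), the last norm is stochastically dominated by $\sqrt\Lambda$ times the norm of an $N\times d$ standard Gaussian matrix. Cauchy–Schwarz bounds the right side by $e^{C\Lambda d/\sigma^2}(t/\varepsilon)^{d/4}$. This is at most $t^{d/8}$, because $\Lambda/\sigma^2+\ell=O(R^7)$. ∎

## 4. Removing the noise

The next lemma bounds how much a test can gain when its Gaussian input has an exact kernel vector. Its Gram-determinant moment calculation follows the method of [6, Lemma 12] and [7]. A separation argument turns the moment bound into a pointwise one.

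**Lemma 8.** Let $Z$ have $n$ independent standard Gaussian rows in a Euclidean space $\mathcal U$ of dimension greater than $n$. Let $\varphi$ be continuous with values in $(0,1]$. There is a finitely supported distribution $\lambda$ on subspaces $V\subset\mathcal U$ of dimension less than $n$ such that, for every unit vector $u\in\mathcal U$,
$$\mathbb E\varphi(ZP_u^\perp)\le2\,(\mathbb E\varphi(Z))^{1-1/n}\sum_V\lambda(V)\operatorname{dist}(u,V)^{-n}.$$

*Proof.* Write $h(u)=\mathbb E\varphi(ZP_u^\perp)$ and $\gamma=(\mathbb E\varphi(Z))^{1-1/n}$. For a probability measure $\nu$ on the sphere, put
$$\mathcal I(\nu)=\sup_{\dim V<n}\int\operatorname{dist}(u,V)^{-n}d\nu(u),\qquad \chi_t(Z)=\int t^{-n}e^{-|Zu|^2/(2t^2)}d\nu(u).$$
A Gaussian integral gives
$$\mathbb E\chi_t^n=\int\det\big(t^2I+\operatorname{Gram}(u_1,\dots,u_n)\big)^{-n/2}d\nu^{\otimes n}.$$
The Gram determinant equals $\prod_i\operatorname{dist}(u_i,\operatorname{span}(u_1,\dots,u_{i-1}))^2$. Integrating in $u_n,\dots,u_1$ in that order gives $\mathbb E\chi_t^n\le\mathcal I(\nu)^n$. As $t\to0$, $\mathbb E[\varphi\chi_t]$ tends to $\int h\,d\nu$. Hölder's inequality therefore gives $\int h\,d\nu\le\gamma\,\mathcal I(\nu)$.

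By monotone convergence, for every $\nu$ one of the continuous functions
$$u\mapsto2\gamma\min(\operatorname{dist}(u,V)^{-n},k)-h(u)\qquad(\dim V<n,\ k\in\mathbb N)$$
has positive integral. Hence some convex combination of these functions is strictly positive on the sphere. Otherwise the Hahn–Banach theorem would separate their convex hull from the open cone of positive functions. That would give a probability measure $\nu$ for which all the integrals are nonpositive. ∎

Let $\mathcal G$ be the event that the $d-1$ nonzero singular values of $G/\sqrt N$ lie in $[\delta/4,3]$. Put
$$\Sigma=G^\top G/N+\sigma^2P_v^\perp .$$
Samples from $N(0,\Sigma)$ are exactly orthogonal to $v$.

**Theorem 9.** If an $S$-bit learner reads $nB$ independent samples from $N(0,\Sigma)$ and outputs a line $X$, then
$$\Pr(\mathcal G,\ \operatorname{dist}(v,X)\le\varepsilon)\le e^{-3\delta d}.$$

*Proof.* Fix the learner's seed and group the samples into $B$ batches of size $n$. Let $M_s$ be the state after batch $s$, with transition kernel $k_s(M_s\mid M_{s-1},\cdot)$.

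We may assume that these kernels are positive and continuous in the batch. Indeed, such kernels approximate any kernel in $L^1$ of the marginal law of a batch. The approximation changes the success probability by an arbitrarily small amount.

Put
$$\eta=R^{-2},\qquad J=\lfloor8\ell/\eta\rfloor+1\le R^3,\qquad\tau=e^{-\lceil R^8\rceil}.$$

**Step 1: a process $\mathsf P$ that runs the learner.** We work on $\mathcal G$. Start with $W_1=\{0\}$. Step $s$ has four parts.

(i) With $G^+$ the pseudoinverse, let
$$\Pi_s=P_{W_s+\mathbb Rv}-vv^\top,\qquad \Theta_s=N\sigma^2(G^+)^\top\Pi_sG^+.$$
Draw $\Gamma_s$ with $n$ independent $N(0,(I+\Theta_s)/N)$ rows. Let $U_s$ be the sum of $W_s$, $\operatorname{row}(\Gamma_sG)$, and $\operatorname{row}(\Gamma_iG)$ over the earlier steps $i$ marked in (iv). If $\operatorname{dist}(v,U_s)<\varepsilon$, stop. Call this a stop of *type I*.

(ii) Let $u_s$ be the unit vector along $P_{W_s}^\perp v$. Give the learner the batch
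$$\Gamma_sG+\sigma Z_sP_{W_s}^\perp P_{u_s}^\perp,$$
and obtain $M_s$. Given $(v,G)$ and the earlier steps, the rows of this batch are independent centered Gaussians with covariance
$$G^\top G/N+\sigma^2\Pi_s+\sigma^2P^\perp_{W_s+\mathbb Rv}=\Sigma .$$
So, up to stopping, the process is a faithful run of the learner.

(iii) Apply Lemma 8 in $W_s^\perp$ to $\varphi(Z)=k_s(M_s\mid M_{s-1},\Gamma_sG+\sigma Z)$. Write $\pi_s=\mathbb E\varphi(Z)$, and let $\lambda_s$ be the resulting distribution. The lemma lets us draw $V_s$ from the support of $\lambda_s$ so that, given $v,G,\Gamma_s$ and the earlier steps, the pair $(M_s,V_s)$ has probability at most
$$2\,\pi_s^{1-1/n}\,\lambda_s(V_s)\operatorname{dist}(u_s,V_s)^{-n}. \tag{12}$$
If $\operatorname{dist}(u_s,V_s)\le\tau$, stop. Call this a stop of *type II*.

(iv) If $\operatorname{dist}(u_s,V_s)\ge e^{-\eta}$, set $W_{s+1}=W_s$. Otherwise *mark* the step. From a fixed $\frac12$-net of the sphere of $V_s$, choose $y$ with $|\langle y,u_s\rangle|\ge|P_{V_s}u_s|/2$, and set $W_{s+1}=W_s+\mathbb Ry$.

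The distribution $\lambda_s$ depends only on $(W_s,\Gamma_sG,M_{s-1},M_s)$, and it can be chosen measurably. For fixed $W_s$ and messages, the strict inequality in the proof of Lemma 8 persists under small changes of $\Gamma_sG$. So countably many distributions suffice, and by induction $W_s$ takes countably many values.

At a marked step, $\langle y,u_s\rangle^2\ge(1-e^{-2\eta})/4\ge\eta/4$. Thus $\operatorname{dist}(v,W_s)^2$ is multiplied by at most $e^{-\eta/4}$. The rule for type I stops then limits the number of marked steps to $J$. Consequently
$$\dim W_s\le J,\quad\dim U_s\le J+(J+1)n\le\delta d,\quad\operatorname{rank}\Theta_s\le J,\quad\|\Theta_s\|\le\vartheta:=16\sigma^2/\delta^2\le\tfrac12 .$$

The matrices $\Gamma_s$ that are drawn satisfy (4), except with probability $e^{-N}$. To see this, fix a unit vector $y$. Each coordinate of $\Gamma_sy$ is conditionally centered Gaussian with variance at most $2/N$. Hence $\mathbb E\exp(\frac N8\sum_s|\Gamma_sy|^2)\le2^{nB/2}$. Markov's inequality and a $\frac12$-net give (4) with constant $32(nB+3N)/N\le\Lambda$. From now on we restrict every event to $\mathcal G$ and (4).

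**Step 2: comparison with noisy protocols.** The *record* of a run is its set of marked steps together with the indices of the chosen net vectors. There are at most $2^B5^{nJ}=e^{o(\delta d)}$ records.

For a fixed record, define a process $\mathsf Q$ with the same prior on $(v,G)$:

* $\Gamma_s$ has independent $N(0,1/N)$ entries;
* the learner receives $\Gamma_sG+\sigma Z_sP_{W_s}^\perp$;
* $V_s$ is drawn from $\lambda_s$;
* $W_s$ is updated as the record prescribes (arbitrarily if the prescribed net vector does not exist).

Under $\mathsf Q$, the pair $(M_s,V_s)$ has conditional probability $\pi_s\lambda_s(V_s)$.

Condition on $\Gamma_1,\dots,\Gamma_s$, and take the later matrices to be zero. The first $s$ steps of $\mathsf Q$ then form a noisy protocol. Its open space is spanned by the rows of $\Gamma_s$ and of the marked $\Gamma_i$, so it has dimension at most $(J+1)n\le d/16$. Its seed holds the coins used to draw the $V_i$. Both $U_s$ and $V_s$ are estimates for this protocol, and so is the final line $X$ when $s=B$.

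Consider paths $(v,G,\Gamma_1,M_1,V_1,\dots)$ that have the given record and end at a given point. By (12), on these paths
$$\frac{d\mathsf P}{d\mathsf Q}\le2^B\,\xi_1\,\xi_2\prod_i\operatorname{dist}(u_i,V_i)^{-n},$$
where $\xi_1$ is the likelihood ratio of the $\Gamma_i$ and $\xi_2=\prod_i\pi_i^{-1/n}$.

The likelihood ratio of $N(0,1+\theta)$ to $N(0,1)$ has second moment $(1-\theta^2)^{-1/2}$ under the latter law. Successive conditioning therefore gives
$$\mathbb E_{\mathsf Q}[\mathbf 1_{\mathcal G}\xi_1^2]\le e^{nBJ\vartheta^2}\le e^{Cd/R^4},\qquad(\mathbb E_{\mathsf Q}\xi_2^n)^{1/n}\le2^{SB/n}\le e^{2d/R^3}.$$
Apart from a final step that causes a type II stop, the distance factors have product at most
$$e^{\eta nB}\,\tau^{-nJ}\le e^{Cd/R}.$$
Let $\mathcal E$ be an event of such paths. Hölder's inequality gives
$$\mathsf P(\mathcal E)\le w\,e^{o(\delta d)}\,\mathsf Q(\mathcal E)^{1/4}. \tag{13}$$
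Here $w=1$, unless the paths end in a type II stop. In that case $w$ is any bound on the last distance factor over $\mathcal E$.

**Step 3: the three ways to succeed.** If the learner succeeds, then either $\mathsf P$ stops or it finishes with $\operatorname{dist}(v,X)\le\varepsilon$. Fix the record and the last step $s$.

For a type I stop, apply Theorem 3 to $U_s$. For a successful finish, apply it to $X$. In both cases (13) bounds the probability by $e^{-(4-o(1))\delta d}$.

For a type II stop, we have $\operatorname{dist}(v,U_s)\ge\varepsilon$ and
$$\operatorname{dist}(v,U_s+V_s)\le\operatorname{dist}(v,W_s+V_s)\le\operatorname{dist}(u_s,V_s).$$
Split according to $e^{-i-1}<\operatorname{dist}(u_s,V_s)\le e^{-i}$, for integers $i\ge R^8$. Lemma 7 and (13) bound the total probability by
$$e^{o(\delta d)}\sum_{i\ge R^8}e^{(i+1)n}e^{-id/32}\le e^{-d}.$$
Distance zero is $\mathsf Q$-null by Lemma 7. It is then $\mathsf P$-null, because $\xi_1$ is finite and $\pi_i\lambda_i(V_i)>0$ on every path.

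Summing over records and last steps, the success probability on $\mathcal G$ is at most
$$e^{-N}+e^{o(\delta d)}\big(e^{-4\delta d}+e^{-d}\big)\le e^{-3\delta d}.\qquad∎$$

## 5. From kernel finding to regression

*Proof of Theorem 1.* We construct regression instances in dimension $d-1$. Take $\delta=16/\sqrt\kappa$. The hypothesis of Theorem 1 in dimension $d-1$ implies (3), after increasing $S$ by one if necessary.

Write $v=(v',v_d)$ and $\Sigma_0=G^\top G/N$. The hard distribution is obtained by conditioning $(v,G)$ on the three events
$$\sqrt\delta\le\frac{v_d}{|v'|}\le\Big(1+\frac1d\Big)\sqrt\delta,\qquad\mathcal G,\qquad e_d^\top\Sigma_0^+e_d\le\frac4\delta . \tag{14}$$

*The conditioning is mild.* The ratio $v_d/|v'|$ has density at least $\pi^{-1}(1+t^2)^{-d/2}$. So the first event has probability at least $2e^{-\delta d}$.

Given $v$, the matrix $G$ is standard Gaussian on $v^\perp$. Since $\sqrt N-\sqrt d\ge\delta\sqrt N/3$ and $\delta^2d\to\infty$, the event $\mathcal G$ has conditional probability $1-o(1)$. The same holds for the third event, because $e_d^\top\Sigma_0^+e_d$ has the law of $N|P_v^\perp e_d|^2/\chi^2_{N-d+2}$. Thus (14) has probability at least $e^{-\delta d}$. It also implies $\delta/2\le v_d^2\le\delta$.

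*The instance.* For $y=(y',y_d)\sim N(0,\Sigma)$, put
$$a=\frac{y'}{\sqrt{10}},\qquad b=-\frac{\sqrt\delta\,y_d}{\sqrt{10}},\qquad x_*=\frac{\sqrt\delta\,v'}{v_d}.$$
Since $\langle y,v\rangle=0$, we have $b=\langle a,x_*\rangle$. Also $1-1/d\le|x_*|\le1$. The covariance $H$ of $a$ satisfies $H\preceq I$, because $\Sigma\preceq10I$.

For the lower bound on $H$, take $x\perp e_d$ and write $x=x_\perp+tv$ with $x_\perp\perp v$. Then $t=-\langle x_\perp,e_d\rangle/v_d$. By (14) and Cauchy–Schwarz,
$$|x_\perp|^2\le\frac{16}{\delta^2}\,x^\top\Sigma_0x,\qquad t^2\le\frac{e_d^\top\Sigma_0^+e_d}{v_d^2}\,x^\top\Sigma_0x\le\frac8{\delta^2}\,x^\top\Sigma_0x .$$
Hence $H\succeq(\delta^2/240)I\succeq\kappa^{-1}I$.

*The reduction.* The map $y\mapsto(a,b)$ is known to the learner, and
$$v=\frac{v_d}{\sqrt\delta}\,(x_*,\sqrt\delta),\qquad 0<\frac{v_d}{\sqrt\delta}\le1 .$$
If $|\hat x-x_*|\le\varepsilon$, then $v$ is within $\varepsilon$ of the line spanned by $(\hat x,\sqrt\delta)$. By Theorem 9, a learner using at most $nB$ samples succeeds on the hard distribution with probability at most
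$$e^{\delta d}e^{-3\delta d}\le e^{-d/\sqrt\kappa}.$$
Finally, $nB\ge Td/16\ge c\,d\sqrt\kappa\log(1/\varepsilon)$. ∎

*Proof of Corollary 2.* The lower bound in part 1 is Theorem 1. For the upper bound, run the method behind (1). Take its jump times from the seed, and round its two vectors after each sample. The error recursion is linear, and the proof of [1, Theorem 4] shows that
$$|x_t-x_*|^2+\kappa^{-1}|z_t-x_*|^2_{H^{-1}}$$
is a supermartingale for the exact recursion. Each rounding error is therefore amplified by at most a factor $\kappa$ in mean square. By the triangle inequality, $O(\log(d\kappa/\varepsilon))$ bits per coordinate suffice. The total is below $S$.

For part 2, apply Theorem 1 with condition number $\min(\kappa,d^{2\alpha/31})$.

For part 3, apply it with $\varepsilon=1/2$ and $\sqrt\kappa=t/(cd\log2)$. On failure, the excess risk $\frac12|\hat x-x_*|_H^2$ is at least $1/(8\kappa)$. ∎
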